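\documentclass[11pt]{amsart}
\usepackage{amssymb, amsmath, amsthm}
\usepackage{hyperref}
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\p}{\partial}
\newcommand{\ud}{\mathrm{d}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\op}{\mathrm{op}}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\IP}[2]{\langle #1, #2\rangle}

\begin{document}
\title{A dimension-free Liouville theorem for $\Z_{2}$-harmonic functions on $\R^{n}$}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that there is an absolute constant $N$ with the following property. In every dimension, a $\Z_2$-harmonic function on $\R^n$ with subquadratic growth depends on at most $N$ variables, and one with quadratic growth either depends on at most $N$ variables or has only harmonic quadrics as blow-downs. The branching set may be singular and non-compact. The ellipsoidal examples of Donaldson and Yan show that the exponent $2$ is optimal. In particular, the classification of singularity models of degree at most two in all dimensions reduces to a single dimension. The proof rests on a spectral theorem: a nontrivial flat real line bundle over Gaussian space has at most $N$ eigenvalues in $[0,1]$, whereas the trivial bundle has $n+1$.
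\end{abstract}

\section{Introduction}\label{S_1}

Let $Z$ be a closed subset of codimension two in a Riemannian manifold, and let $L$ be a flat Euclidean line bundle over its complement. Harmonic functions, $1$-forms and spinors with coefficients in $L$ are two-valued objects, defined up to sign. Under suitable conditions along $Z$ they are called $\Z_2$-harmonic. They describe limits of solutions in gauge theory \cite{Tau13,HW15}, branched deformations of special Lagrangians \cite{He23}, adiabatic limits of $G_2$ manifolds \cite{Don17}, and branch points of minimal hypersurfaces \cite{SW16}.

In these problems the local behavior is governed by solutions on $\R^n$. Homogeneous solutions model the singular points, and entire solutions model the ways in which branching sets form and degenerate. The first range to understand is growth at most $2$, where $\ud u$ vanishes no faster than at a simple zero. In this paper we show that above a fixed dimension the only new models in this range are asymptotic to quadrics.

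We work in the class of Simon and Wickramasekera \cite{SW16}. A \textbf{$\Z_2$-harmonic function} on $\R^n$ is a two-valued function $\pm u\not\equiv0$, locally of class $C^{1,\alpha}$ for some $\alpha>0$, which is given by a harmonic function and its negative near each point outside
\[
K=\{u=0,\ \nabla u=0\}.
\]
Thus $u$ is a harmonic section of a flat line bundle $L$ over $\R^n\setminus K$. The non-degenerate functions of Donaldson \cite{Don21}, which behave like $\mathrm{Re}(\zeta^{3/2})$ along a smooth branching set, belong to this class. We assume nothing about the regularity of $K$. The \textbf{rank} of $u$ is the dimension of the span of $\p_1u,\dots,\p_nu$. It is the least number of variables on which $u$ depends after a rotation. A \textbf{blow-down} of $u$ is a limit of $u(R_j\,\cdot)/\|u(R_j\,\cdot)\|_{L^2(B_1)}$ with $R_j\to\infty$.

Yan \cite{Yan25} constructed non-degenerate examples on every $\R^n$, $n\geq3$, which branch along codimension-two ellipsoids and grow quadratically. Donaldson \cite{Don25} obtained those on $\R^3$ by a twistor method, and Zhou \cite{Zho26} found an example branched along a parabola. Li, Mashayekhi and Zhang \cite{LMZ26} proved that the ellipsoidal examples are the only ones whose branching set is smooth and compact and which are asymptotic to a non-degenerate quadric. These results concern solutions with a polynomial asymptote. There are also homogeneous solutions that branch all the way to infinity, such as $\mathrm{Re}(z^{3/2})$ and the polyhedral examples of Taubes and Wu \cite{TW20,TW26}, and these have not been classified. One might expect new ones of low degree in each new dimension, as happens for minimal cones of low density. Our main theorem rules this out.

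\begin{theorem}\label{Thm_Main}
There is an absolute constant $N$ with the following property. Let $n$ be arbitrary, and let $u$ be a $\Z_2$-harmonic function on $\R^n$ with $|u|=O(|x|^{d})$ at infinity.
\begin{enumerate}
\item If $d<2$, then $u$ depends on at most $N$ variables.
\item If $d=2$, then either $u$ depends on at most $N$ variables, or every blow-down of $u$ is $\pm q$ for a harmonic quadratic form $q$.
\end{enumerate}
\end{theorem}

Yan's examples depend on all $n$ variables. Hence for $n>N$ they have the slowest growth possible for a function that is not a cylinder. For singularity models the statement is as follows.

\begin{theorem}\label{Thm_Cone}
A homogeneous $\Z_2$-harmonic function of degree at most $2$ either depends on at most $N$ variables or is a harmonic quadratic form, up to sign.
\end{theorem}

\begin{remark}
It follows that the set of degrees in $[1,2]$ of homogeneous $\Z_2$-harmonic functions on $\R^n$ is the same for all $n\geq N$. Any gap in this set is therefore uniform in the dimension. The theorem also applies to harmonic maps into trees (Remark \ref{Rmk_Tree}), whose singularities of order $3/2$ are studied in \cite{OV24}.
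\end{remark}

Both theorems come from a statement about line bundles alone. Let $Z\subset\R^n$ be a closed set of zero capacity, and let $L$ be a flat Euclidean line bundle over $\R^n\setminus Z$. Consider the Ornstein--Uhlenbeck operator $-\Delta+x\cdot\nabla$ on sections of $L$. If $L$ is trivial, it has $n+1$ eigenvalues in $[0,1]$, given by the affine functions.

\begin{theorem}\label{Thm_Spec}
There is an absolute constant $N_0$ such that, for all $n$ and $Z$, every nontrivial $L$ has at most $N_0$ eigenvalues in $[0,1]$, counted with multiplicity.
\end{theorem}

The derivatives of a homogeneous function of degree $\mu$ are eigensections with eigenvalue $\mu-1$, and this is the link with Theorem \ref{Thm_Cone}. The same observation gives a result for vector-valued objects, such as $\Z_2$-harmonic spinors and tangent maps of two-valued Dirichlet minimizers.

\begin{corollary}\label{Cor_Vec}
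Let $F$ be a locally bounded harmonic section of $L\otimes\R^m$, homogeneous of degree at most $1$. Then either $F$ takes values in a subspace of dimension at most $N_0$, or $F$ is a linear map, up to sign.
\end{corollary}

The known bounds for spaces of harmonic sections of polynomial growth \cite{CM97,Li97}, like the related codimension bounds in \cite{CM20}, grow with the dimension. They cannot distinguish $L$ from the trivial bundle. Our proof of Theorem \ref{Thm_Spec} has two steps. First we show that a large orthonormal family $F$ of low eigensections is close to a linear map, up to sign. This uses the Hermite expansion of the single-valued matrix $F\otimes F$, and is in the spirit of the level-one inequalities and of the Friedgut--Kalai--Naor theorem \cite{FKN02} for Boolean functions. Then we show that the error is bounded by a small multiple of itself.

The constant $N$ given by the proof is very large. We do not determine its best value, and we do not classify the solutions in dimensions up to $N$.

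\section{The Gaussian spectrum on $\R^n$}\label{S_2}

Throughout, $C$ denotes an absolute constant unless stated otherwise. We write $\gamma$ for the standard Gaussian measure on $\R^n$, $\E$ for integration against it, and $\|\cdot\|$ for the $L^2$ norm. For matrices, $|\cdot|$ is the Hilbert--Schmidt norm and $|\cdot|_{\op}$ is the operator norm.

Every $h\in H^1(\gamma)$ has an orthogonal Hermite expansion $h=\sum_{d\geq0}h_d$, and $\|\nabla h\|^2=\sum d\|h_d\|^2$. For a set $U$ with $\gamma(U)\leq\delta<1$ we have
\begin{equation}\label{Eqn_Small}
\E[\one_Uh^2]\leq\frac{2}{\log(1/\delta)}\big(\|\nabla h\|^2+\|h\|^2\big).
\end{equation}
To see this, take $\varphi=\one_U\log(1/\delta)$ in the entropy inequality $\E[\varphi h^2]\leq\mathrm{Ent}(h^2)+\|h\|^2\log\E e^{\varphi}$, and use Gross's inequality $\mathrm{Ent}(h^2)\leq2\|\nabla h\|^2$ \cite{Gro75}.

Let $Z$ and $L$ be as in Theorem \ref{Thm_Spec}. The set $\R^n\setminus Z$ is connected. Let $H(L)$ be the space of sections with $\|f\|^2+\|\nabla f\|^2<\infty$. Since $Z$ has zero capacity, smooth sections with compact support in $\R^n\setminus Z$ are dense in $H(L)$, and $H(L)=H^1(\gamma)$ when $L$ is trivial. In particular, a Lipschitz function of $x$ and of finitely many elements of $H(L)$ lies in $H^1(\gamma)$ if it is even in these sections, and in $H(L)$ if it is odd.

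An \textbf{eigensection} with eigenvalue $\lambda$ is an $f\in H(L)$ such that $\E\IP{\nabla f}{\nabla g}=\lambda\E\IP{f}{g}$ for all $g\in H(L)$. It is real analytic off $Z$.

\begin{lemma}\label{Lemma_Dom}
The spectrum is a discrete sequence $\lambda_1(L)\leq\lambda_2(L)\leq\cdots$, with at most $2^{n+3}$ terms in $[0,2]$. If $f$ is a sum of eigensections with eigenvalues at most $1$, then $\E|f|^4\leq9\|f\|^4$.
\end{lemma}

\begin{proof}
Let $P_t^L$ and $P_t$ be the semigroups on sections and on functions. Kato's inequality gives $|P_t^Lg|\leq P_t|g|$ \cite{HSU77}. Comparing Hilbert--Schmidt norms at $t=1/2$, we get $\sum e^{-\lambda_j}\leq(1-e^{-1})^{-n}\leq 2^n$. This proves the first assertion.

For the second, take $e^{2t}=3$ and write $f=P_t^Lg$ with $\|g\|\leq\sqrt3\|f\|$. Nelson's inequality \cite{Nel73} says that $P_t$ is a contraction from $L^2$ to $L^4$.
\end{proof}

\subsection{Harmonic sections, cones and cylinders}\label{S_2_1}
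Let $f$ be a harmonic section of $L$ with $|f|\leq C_f(1+|x|)^k$. Using cutoff functions of small capacity around $Z$, we obtain Caccioppoli's inequality $\int\eta^2|\nabla f|^2\leq4\int f^2|\nabla\eta|^2$ for all $\eta\in C_c^\infty(\R^n)$. Hence $f\in H(L)$, and for two such sections
\begin{equation}\label{Eqn_Prod}
\Delta\IP{f}{g}=2\IP{\nabla f}{\nabla g}
\end{equation}
as distributions on $\R^n$. If $f$ is homogeneous of degree $\nu$, then $x\cdot\nabla f=\nu f$, so $f$ is an eigensection with eigenvalue $\nu$.

Suppose that $Z$ is a cone, and let $S$ be the sphere of radius $\sqrt{n-1}$. Write the eigenvalues of the Laplacian on $L|_S$ as
\begin{equation}\label{Eqn_Sphere}
\frac{\nu_j(\nu_j+n-2)}{n-1},\qquad 0\leq\nu_1\leq\nu_2\leq\cdots.
\end{equation}
The eigensections on $S$ extend to homogeneous harmonic sections of degree $\nu_j$. Separation of variables shows that the Gaussian spectrum consists of the numbers $\nu_j+2k$ with $k\in\Z_{\geq0}$. In particular $\lambda_1(L)=\nu_1$.

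If $L$ is pulled back from a bundle $L'$ by an orthogonal projection $\R^n\to\R^k$, its eigensections are spanned by products of those of $L'$ with Hermite polynomials on $\R^{n-k}$. Hence
\begin{equation}\label{Eqn_Cyl}
\text{$L$ and $L'$ have the same eigenvalues below $1+\lambda_1(L')$.}
\end{equation}

\section{Rigidity of the low spectrum}\label{S_3}

In this section we prove Theorem \ref{Thm_Spec}. Let $F=(f_1,\dots,f_m)$ be an orthonormal family of eigensections with eigenvalues at most $1$, and let $\Lambda$ be the diagonal matrix of these eigenvalues. We regard $F$ as a map to $\R^m$, defined up to sign.

\subsection{Approximation by a linear map}\label{S_3_1}
The matrix $M=FF^{T}$ is single-valued. Let $M=\sum M_d$ be its Hermite expansion, and put $w_d=\|M_d\|^2$. Since $M_0=I$, we have $w_0=m$.

\begin{lemma}\label{Lemma_Quad}
We have
\[
\|M-M_2\|^2+\big\||F|^2-m\big\|^2\leq Cm^{3/2}.
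\]
If all the eigenvalues are at most $1/2$, then $m\leq C$.
\end{lemma}

\begin{proof}
By Lemma \ref{Lemma_Dom}, $\E\IP{F}{e}^4\leq9$ for every unit vector $e\in\R^m$. Hence $m^2\leq\E|F|^4\leq9m^2$.

We first bound $w_1$. The function $e^TM_1e$ is the linear part of $\IP{F}{e}^2$, so it is a centered Gaussian variable of variance at most $9$. The unit sphere of $\R^m$ has a $\frac14$-net with at most $9^m$ points, and $|M_1|_{\op}$ is at most twice the maximum of $|e^TM_1e|$ over this net. The standard bound for a maximum of Gaussian variables gives $\E|M_1|_{\op}^2\leq Cm$. Therefore
\begin{equation}\label{Eqn_w1}
w_1=\E[F^TM_1F]\leq\big(\E|M_1|_{\op}^2\big)^{1/2}\big(\E|F|^4\big)^{1/2}\leq Cm^{3/2}.
\end{equation}

Let $\lambda_*$ be the largest of the eigenvalues. Test the equation for $F$ with $\min(|F|^2,k)F$ and let $k\to\infty$. This gives
\[
\E\big[|F|^2|\nabla F|^2\big]+\tfrac12\big\|\nabla|F|^2\big\|^2\leq\lambda_*\E|F|^4.
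\]
Pointwise, $|M|^2=|F|^4$ and $|\nabla M|^2=2|F|^2|\nabla F|^2+\frac12|\nabla|F|^2|^2$. Thus $M\in H^1(\gamma)$ and
\begin{equation}\label{Eqn_Sum}
\sum_{d\geq0}(d-2\lambda_*)w_d+\tfrac12\big\|\nabla|F|^2\big\|^2\leq0.
\end{equation}
Since $\lambda_*\leq1$, we obtain
\[
\sum_{d\geq3}w_d+\tfrac12\big\|\nabla|F|^2\big\|^2\leq2w_0+w_1.
\]
The first assertion now follows from \eqref{Eqn_w1} and the Poincar\'e inequality.

If $\lambda_*\leq1/2$, then \eqref{Eqn_Sum} gives $\sum_{d\geq2}w_d\leq m$. Hence $m^2\leq\sum_d w_d\leq2m+Cm^{3/2}$.
\end{proof}

So $M$ has rank one and is nearly a quadratic polynomial. We recover its square root by polarization. For an affine map $\ell:\R^n\to\R^m$, put
\[
D(\ell)=\E\min_{\pm}|F\mp\ell|^2.
\]

\begin{lemma}\label{Lemma_Lin}
There is a linear map $\ell$ with $D(\ell)\leq Cm^{3/4}$.
\end{lemma}

\begin{proof}
We may assume that $m$ is large. Put $\epsilon=m^{-1/4}$. Choose a measurable trivialization of $L$. By analyticity $F\neq0$ almost everywhere, so we can set $\hat F=F/|F|$ and $P=\hat F\hat F^T$. Let $T=M_2/m$. Lemma \ref{Lemma_Quad} gives $\|P-T\|\leq C\epsilon$.

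Write $T(x)=\sum T_{ij}(x_ix_j-\delta_{ij})$ with $T_{ij}=T_{ji}$, and put $T(x,y)=\sum T_{ij}x_iy_j$. Let $x,y$ be independent Gaussian vectors. Then $x_\theta=x\cos\theta+y\sin\theta$ is also a standard Gaussian vector. In this proof $O(\cdot)$ refers to the norm of $L^2(\gamma\otimes\gamma)$. Uniformly in $\theta$,
\begin{equation}\label{Eqn_Polar}
P(x_\theta)=\cos^2\theta\,P(x)+\sin^2\theta\,P(y)+\sin2\theta\,T(x,y)+O(\epsilon),
\end{equation}
because $T$ satisfies this identity with no error.

Let $f,g,h,k$ be the values of $\hat F$ at $x,y,x_{\pi/4},x_{-\pi/4}$. Since $\E T=0$, we have $\E\IP{f}{g}^2=|\E P|^2\leq C\epsilon^2$. The vectors $x_{\pm\pi/4}$ are also independent, so
\[
\IP{f}{g}=O(\epsilon),\qquad\IP{h}{k}=O(\epsilon).
\]
Taking $\theta=\pm\pi/4$ in \eqref{Eqn_Polar} gives
\[
J:=hh^T+kk^T=ff^T+gg^T+O(\epsilon),\qquad hh^T-kk^T=2T(x,y)+O(\epsilon).
\]
Next put $\xi=f^TT(x,y)f$. Since $f^TP(x_{\pm\theta})f\leq1$, equation \eqref{Eqn_Polar} gives $|\xi|\sin2\theta\leq\sin^2\theta+O(\epsilon)$. With $\theta=\sqrt\epsilon$ we get $\xi=O(\sqrt\epsilon)$.

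Consider the bounded vector $v=\IP{h}{f}h-\IP{k}{f}k$. The relations above give
\begin{gather*}
v=2T(x,y)f+O(\epsilon),\qquad\IP{v}{f}=2\xi+O(\epsilon)=O(\sqrt\epsilon),\\
|v|^2=f^TJf+O(\epsilon)=1+O(\epsilon),\\
v=Jv+O(\epsilon)=\IP{v}{f}f+\IP{v}{g}g+O(\epsilon).
\end{gather*}
Hence $v=\IP{v}{g}g+O(\sqrt\epsilon)$ and $|\IP{v}{g}|=1+O(\sqrt\epsilon)$. It follows that
\[
\min_\pm|2T(x,y)f\mp g|=O(\sqrt\epsilon).
\]
Fix an $x$ for which the mean square of this quantity over $y$ is at most $C\epsilon$. The map $\ell(y)=2\sqrt m\,T(x,y)\hat F(x)$ is linear in $y$. Finally, $\|F-\sqrt m\hat F\|^2\leq\||F|^2-m\|^2/m\leq C\sqrt m$. So $D(\ell)\leq Cm\epsilon$.
\end{proof}

\subsection{From approximation to equality}\label{S_3_2}
The argument of this subsection will be used again on the sphere. So here the base is either $(\R^n,\gamma)$ or the sphere $S$ of radius $\sqrt{n-1}$, $n\geq3$, with its uniform probability measure. We denote the measure by $\vol$ and the integral by $\E$. In both cases the affine functions are the sums of eigenfunctions with eigenvalues $0$ and $1$, and the rest of the scalar spectrum lies in $[2,\infty)$.

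Assume that the eigenvalues of $F$ lie in $[1/2,1]$. The function $D$ is continuous and proper on the space of affine maps. Let $\ell=Ax+b$ minimize it, and assume that $D(\ell)<m$. Then $\IP{F}{\ell}$ does not vanish identically, so by analyticity it is nonzero almost everywhere. Let $s$ be its sign. This is a unit section of $L$, parallel on an open set of full measure. On that set define
\[
W=sF-\ell,\qquad\nabla W=s\nabla F-\nabla\ell,\qquad w=|W|.
\]
The map $W$ may jump where $\IP{F}{\ell}=0$, and $\nabla W$ ignores these jumps. But $w=\min_\pm|F\mp\ell|$ lies in $H^1$, and $|\nabla w|\leq|\nabla W|$. Put
\[
\cE=\|\nabla W\|^2+\|w\|^2,\qquad B=\{w>|\ell|/4\}.
\]

Since $\ell$ also minimizes $\|sF-\ell'\|$ among affine maps $\ell'$, the components of $W$ are orthogonal to all affine functions. Therefore
\begin{equation}\label{Eqn_Bessel}
b=\E[sF],\qquad\E[\ell\ell^T]+\E[WW^T]=I.
\end{equation}
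In particular $|b|\leq1$ and $|A|_{\op}\leq2$, with $|A|_{\op}\leq1$ in the Gaussian case. Hence $|\nabla\ell|^2\leq4m$ and $|\nabla F|_{\op}\leq2+|\nabla W|$.

We will replace $s$ by continuous sections. Let $\chi(t)=\max(-1,\min(1,4t))$, and for $r\geq0$ put
\[
\sigma_r=\chi\Big(\frac{\IP{F}{\ell}}{|F|^2+|\ell|^2+r^2}\Big),\qquad B_r=B\cup\{|\ell|<2r\}.
\]
Then $0\leq s\sigma_r\leq1$. Off $B_r$ we have $\IP{sF}{\ell}\geq\frac34|\ell|^2$, and the denominator is at most $3|\ell|^2$. So $\sigma_r=s$ off $B_r$, and
\begin{equation}\label{Eqn_Sigma}
|\nabla\sigma_r|\leq\frac{C\,\one_{B_r}(1+|\nabla W|)}{(|F|^2+|\ell|^2+r^2)^{1/2}}.
\end{equation}

\begin{lemma}\label{Lemma_b}
For every $r>0$,
\[
|b|\leq\frac{C}{r}\big(\cE+\vol(B_r)\big)+\vol(B_r)^{1/2}.
\]
\end{lemma}

\begin{proof}
Test the equation of each $f_a$ with $\sigma_r\in H(L)$. This gives $\Lambda\E[\sigma_rF]=\E[(\nabla F)\nabla\sigma_r]$. By \eqref{Eqn_Sigma} and $\Lambda\geq1/2$,
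\[
|\E[\sigma_rF]|\leq\frac Cr\,\E\big[\one_{B_r}(1+|\nabla W|)^2\big].
\]
Bessel's inequality gives $|\E[(s-\sigma_r)F]|\leq\|s-\sigma_r\|\leq\vol(B_r)^{1/2}$. Now use \eqref{Eqn_Bessel}.
\end{proof}

\begin{lemma}\label{Lemma_Absorb}
There is an absolute constant $\delta_*>0$ such that, if
\begin{equation}\label{Eqn_Hyp}
\E\big[\one_B(m+w^2)\big]\leq\delta_*\cE\qquad\text{and}\qquad|b|^2\leq\delta_*\cE,
\end{equation}
then $\cE=0$, that is, $F=\pm\ell$.
\end{lemma}

\begin{proof}
We bound $\|\nabla W\|^2$ from above and from below.

\emph{Upper bound.} Put $a=\|\nabla\ell\|^2=\|\ell-b\|^2=\E\IP{sF}{\ell-b}$. By \eqref{Eqn_Bessel},
\[
\|\nabla F\|^2\leq m=a+|b|^2+\|w\|^2.
\]
Let $\sigma=\sigma_0$. The map $\sigma F$ is a Lipschitz function of $(F,\ell)$ which is even in $F$, so it lies in $H^1$. Since $\ell-b$ has eigenvalue $1$, we have $\E\IP{\nabla(\sigma F)}{\nabla\ell}=\E\IP{\sigma F}{\ell-b}$. Hence
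\begin{align*}
\E\IP{s\nabla F}{\nabla\ell}-a={}&\E\IP{(s-\sigma)\nabla F}{\nabla\ell}-\E\IP{\nabla\sigma}{(\nabla\ell)^TF}\\
&-\E\IP{(s-\sigma)F}{\ell-b}.
\end{align*}
All three integrands vanish off $B$. On $B$ we have $|\ell|\leq4w$ and $|F|\leq5w$. Using \eqref{Eqn_Sigma}, the three integrands are bounded there by
\[
C\big(m+\sqrt m\,|\nabla W|\big),\qquad C(1+|\nabla W|),\qquad C(1+w^2).
\]
By \eqref{Eqn_Hyp} and the Cauchy--Schwarz inequality, the right side is at most $C\sqrt{\delta_*}\,\cE$ in absolute value. Expanding $\|s\nabla F-\nabla\ell\|^2$, we conclude that
\begin{equation}\label{Eqn_Upper}
\|\nabla W\|^2\leq\|w\|^2+C\sqrt{\delta_*}\,\cE.
\end{equation}

\emph{Lower bound.} Define
\[
\widetilde W=\min\big(w,(|\ell|/2-w)_+\big)\,W/w.
\]
This equals $W$ off $B$, and it vanishes where $w\geq|\ell|/2$. The latter set contains $\{\IP{F}{\ell}=0\}$. So $\widetilde W$ is a Lipschitz function of $(F,\ell)$, even in $F$, and it lies in $H^1$. The formula is $1$-Lipschitz in $W$ and $\frac12$-Lipschitz in $|\ell|$, so
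\[
|\nabla\widetilde W|\leq|\nabla W|+\one_B,\qquad|\widetilde W-W|\leq\one_Bw.
\]
Let $\Pi$ be the orthogonal projection onto the affine maps. Since $\Pi W=0$,
\[
\|\nabla W\|+\vol(B)^{1/2}\geq\|\nabla\widetilde W\|\geq\sqrt2\,\|(1-\Pi)\widetilde W\|\geq\sqrt2\big(\|w\|-\|\one_Bw\|\big).
\]
By \eqref{Eqn_Hyp}, this gives
\begin{equation}\label{Eqn_Lower}
2\|w\|^2\leq\|\nabla W\|^2+C\sqrt{\delta_*}\,\cE.
\end{equation}
Together, \eqref{Eqn_Upper} and \eqref{Eqn_Lower} imply $\cE\leq C\sqrt{\delta_*}\,\cE$. We choose $\delta_*$ so that $C\sqrt{\delta_*}<1$.
\end{proof}

\subsection{Proof of Theorem \ref{Thm_Spec}}\label{S_3_3}
Suppose that $L$ has more than $N_0$ eigenvalues in $[0,1]$. By Lemma \ref{Lemma_Quad}, at most $C$ of them are at most $1/2$. So we can take $F$ with eigenvalues in $[1/2,1]$ and $m\geq N_0-C$. Let $\ell$ be as in Section \ref{S_3_2}. By Lemma \ref{Lemma_Lin} and \eqref{Eqn_Bessel},
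\[
\|w\|^2\leq Cm^{3/4},\qquad|A|_{\op}\leq1,\qquad|A|^2=m-|b|^2-\|w\|^2\geq m/2+9
\]
when $m$ is large. In particular $A$ has rank at least $m/2+9$. Suppose that $\cE>0$. We verify \eqref{Eqn_Hyp} for large $m$.

\emph{Step 1: a Hardy inequality.} We claim that for $h\in H^1(\gamma)$,
\begin{equation}\label{Eqn_Hardy}
\E\frac{h^2}{|\ell|^2}\leq\frac{C}{m^2}\|\nabla h\|^2+\frac Cm\|h\|^2,\qquad\E|\ell|^{-8}\leq\frac{C}{m^4}.
\end{equation}
For $1\leq k\leq4$, consider the vector field $X=A^T\ell/|\ell|^{2k}$. It satisfies
\begin{gather*}
\operatorname{div}X\geq(|A|^2-2k)|\ell|^{-2k},\qquad|X|\leq|\ell|^{1-2k},\\
x\cdot X=\IP{\ell-b}{\ell}|\ell|^{-2k}\leq(2|\ell|^2+1)|\ell|^{-2k}.
\end{gather*}
These singularities are integrable, because $A$ has large rank. For smooth $h$ with $h$ and $\nabla h$ bounded, the identity $\E[h^2(\operatorname{div}X-x\cdot X)]=-2\E[h\nabla h\cdot X]$ gives
\[
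\frac m2\,\E\big[h^2|\ell|^{-2k}\big]\leq2\E\big[h^2|\ell|^{2-2k}\big]+2\E\big[|h||\nabla h||\ell|^{1-2k}\big].
\]
The case $k=1$ and density give the first inequality in \eqref{Eqn_Hardy}. Taking $h=1$ and $k=1,\dots,4$ gives the second.

\emph{Step 2: the set $B$.} Let $B'=\{w>|\ell|/8\}\supset B$. For $t=m^{-1/20}$ we have
\[
\gamma(B')\leq\gamma\{|\ell|^2\leq tm\}+\frac{64\|w\|^2}{tm}\leq Ct^4+\frac{Cm^{-1/4}}{t}\leq Cm^{-1/5}.
\]
So \eqref{Eqn_Small} gives $\E[\one_{B'}w^2]\leq C\cE/\log m$. Applying \eqref{Eqn_Hardy} to $w$ also gives $\gamma(B')\leq C\cE/m$.

Now let $h=(w-|\ell|/8)_+$. It vanishes off $B'$, so $\|\nabla h\|^2\leq C\cE$ and $\|h\|^2\leq C\cE/\log m$. On $B$ we have $h\geq|\ell|/8$. By \eqref{Eqn_Hardy}, $\gamma(B)\leq C\cE/(m\log m)$. Therefore
\[
\E\big[\one_B(m+w^2)\big]\leq\frac{C\cE}{\log m}.
\]

\emph{Step 3: the constant term.} We claim that $|b|^2\leq C\cE/\sqrt m$. If $\cE>\sqrt m$, this follows from $|b|\leq1$. Otherwise put $t=(\cE^2/m)^{1/10}\leq1$ and $r=t\sqrt m$. By Step 2 and \eqref{Eqn_Hardy}, $\gamma(B_r)\leq C\cE/m+Ct^8$. Lemma \ref{Lemma_b} then gives
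\[
|b|^2\leq C\Big(\frac{\cE^2}{mt^2}+t^8+\frac{\cE}{m}\Big)\leq C\Big(\frac{\cE^{8/5}}{m^{4/5}}+\frac{\cE}{m}\Big)\leq\frac{C\cE}{\sqrt m}.
\]

Thus \eqref{Eqn_Hyp} holds once $N_0$ exceeds an absolute constant, and Lemma \ref{Lemma_Absorb} contradicts $\cE>0$. So $F=\pm\ell$. Then $\IP{F}{\ell}/|\ell|^2$ is a continuous unit section of $L$ off $\{\ell=0\}$. This set is empty or is an affine subspace of codimension at least $3$, so removing it does not change the fundamental group of $\R^n\setminus Z$. Hence $L$ is trivial. \qed

\begin{proof}[Proof of Corollary \ref{Cor_Vec}]
By Section \ref{S_2_1}, the components of $F$ are eigensections with eigenvalue at most $1$. If they span a space of dimension greater than $N_0$, then $L$ is trivial. The components are then homogeneous harmonic polynomials, necessarily of degree one.
\end{proof}

\section{Homogeneous $\Z_2$-harmonic functions}\label{S_4}

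Let $u$ be a $\Z_2$-harmonic function. Krummel and Wickramasekera \cite{KW13} proved that its branch set is countably $(n-2)$-rectifiable. Near any other point of $K$, the set $K$ is the singular set of an ordinary harmonic function. So $K$ has $\sigma$-finite $(n-2)$-dimensional measure, and hence zero capacity. The results above therefore apply with $Z=K$.

\begin{proof}[Proof of Theorem \ref{Thm_Cone}]
Apply Corollary \ref{Cor_Vec} to $F=\nabla u$. Either $u$ has rank at most $N_0$, or $\nabla u$ is linear up to sign.
\end{proof}

\begin{remark}\label{Rmk_Tree}
This proof uses only that the singular set has zero capacity and that the gradient is locally bounded. A harmonic map into a finite tree is locally Lipschitz, and near a regular point it is a harmonic function with values in a geodesic \cite{GS92}. Its singular set is countably $(n-2)$-rectifiable \cite{Dee22}. Hence a homogeneous harmonic map into a tree of order at most $2$ either depends on at most $N_0$ variables or has, up to sign, the differential of a harmonic quadratic form.
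\end{remark}

To pass to entire solutions, we need to know that branched cones stay a definite distance away from the quadrics.

\begin{prop}\label{Prop_Gap}
There are absolute constants $\delta\in(0,1/2]$ and $N_1$ with the following property. If $u$ is a homogeneous $\Z_2$-harmonic function of degree at most $2$ whose bundle $L$ is nontrivial, then
\[
\lambda_1(L)\geq\delta,\qquad\lambda_j(L)\geq1+\delta\quad\text{for all }j>N_1.
\]
\end{prop}

\begin{proof}
By the proof of Theorem \ref{Thm_Cone}, $u$ has rank at most $N_0$. In view of \eqref{Eqn_Cyl}, we may discard the variables on which $u$ does not depend, and assume that $u$ has rank $n\leq N_0$. By \eqref{Eqn_Cyl} and Lemma \ref{Lemma_Dom}, the second assertion then follows from the first, with $N_1=2^{N_0+3}$.

For $n=1$ the bundle is trivial, and for $n=2$ we have $\lambda_1(L)=1/2$. So suppose that for some fixed $3\leq n\leq N_0$ there is a sequence of examples with $\lambda_1(L)\to0$. We omit the index of the sequence and work on the sphere $S$. In this proof constants may depend on $n$.

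By \eqref{Eqn_Sphere}, there is a unit eigensection $\phi$ on $S$ with eigenvalue $\kappa\to0$. Let $F$ be an orthonormal basis of the span of the $\p_ju|_S$. It has $m=n$ components, all with the same eigenvalue $\lambda\leq1$. The functions $|\phi|$ and $|F|$ are subsolutions of $-\Delta h\leq h$, so they are uniformly bounded. The Poincar\'e inequality gives $|\phi|\to1$ in $L^2$.

Let $f$ be a unit vector in the span of the components of $F$. Testing its equation with $\phi^2f$, we obtain
\[
\|\nabla(\phi f)\|^2=\lambda\|\phi f\|^2+\E\big[f^2|\nabla\phi|^2\big]=\lambda+o(1),\qquad\|\phi f\|^2=1+o(1).
\]
If we choose $f$ orthogonal to $\phi$, then the function $\phi f$ has mean zero, so $\lambda\geq1-o(1)$. Hence $\lambda>\kappa$, and every component of $F$ is orthogonal to $\phi$.

The components of $\phi F$ thus have mean zero, are asymptotically orthonormal, and have energy at most $1+o(1)$. Along a subsequence, $\phi F$ converges in $L^2$ to a linear map $\ell_0$ with orthonormal components. \emph{Because $m=n$, we have $|\ell_0|\equiv\sqrt n$ on $S$.}

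Let $\ell$ minimize $D$, as in Section \ref{S_3_2}. Then $D(\ell)\leq D(\ell_0)\to0$. Any limit of $\ell$ is an affine map which equals $\pm\ell_0$ at each point, so it is $\ell_0$ or $-\ell_0$. Hence $b\to0$, and eventually $|\ell|\geq1$ on $S$.

On $B$ we then have $w>1/4$, so $\vol(B)\leq16\|w\|^2\to0$. The Sobolev inequality, for some exponent $p>2$, gives
\[
\E\big[\one_B(m+w^2)\big]\leq C\,\E[\one_Bw^2]\leq C\vol(B)^{1-2/p}\cE=o(1)\cE.
\]
For $r=1/2$ we have $B_r=B$. So Lemma \ref{Lemma_b} gives $|b|\leq C\cE+o(1)\sqrt{\cE}$. Multiplying by $|b|=o(1)$ and absorbing, we get $|b|^2=o(1)\cE$. By Lemma \ref{Lemma_Absorb}, $F=\pm\ell$ far along the sequence. Since $\ell$ does not vanish on $S$, the bundle $L$ is trivial. This is a contradiction.
\end{proof}

\section{Asymptotic behavior of $\Z_2$-harmonic functions}\label{S_5}

We use the monotonicity of the frequency function and the interior $C^{1,\alpha}$ estimate of Simon and Wickramasekera \cite{SW16} (see also \cite{KW13}). They have the following standard consequence.

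\begin{prop}\label{Prop_Blow}
Let $u$ be a non-constant $\Z_2$-harmonic function on $\R^n$ with $|u|=O(|x|^d)$. Then its frequency has a limit $\mu\in[1,d]$ at infinity, and $|\nabla u|=O(|x|^{\mu-1})$. For every sequence $R_j\to\infty$, a subsequence of $u(R_j\,\cdot)/\|u(R_j\,\cdot)\|_{L^2(B_1)}$ converges in $C^1_{loc}$ to a homogeneous $\Z_2$-harmonic function of degree $\mu$.
\end{prop}

The blow-down is not known to be unique, so we will follow the spectrum through all scales. Let $L_R$ be the bundle of $u(R\,\cdot)$.

\begin{lemma}\label{Lemma_Cont}
Let $u_j\to u_\infty$ in $C^1_{loc}$ be $\Z_2$-harmonic functions on $\R^n$, with bundles $L^j$ and $L^\infty$. Then $\lambda_k(L^j)\to\lambda_k(L^\infty)$ for every $k$.
\end{lemma}

\begin{proof}
On a compact subset of $\R^n\setminus K_\infty$, the $1$-jet of $u_\infty$ is bounded away from zero. For large $j$, matching the $1$-jet of $u_j$ with the nearer of the two values of the $1$-jet of $u_\infty$ identifies $L^j$ with $L^\infty$ there. Sections supported in such sets are dense in $H(L^\infty)$. So the min-max principle gives $\limsup\lambda_k(L^j)\leq\lambda_k(L^\infty)$.

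Conversely, take the first $k$ orthonormal eigensections of $L^j$. Along a subsequence they converge on compact subsets of $\R^n\setminus K_\infty$, weakly in $H^1$ and strongly in $L^2$. Applying \eqref{Eqn_Small} to their absolute values shows that no mass is lost. The limits are therefore orthonormal elements of $H(L^\infty)$. Lower semicontinuity of the energy gives $\lambda_k(L^\infty)\leq\liminf\lambda_k(L^j)$.
\end{proof}

The next lemma is a Gaussian version of the determinant argument of \cite{CM97,Li97}.

\begin{lemma}\label{Lemma_Det}
If $u$ has rank $m$ and $|\nabla u|=O(|x|^\nu)$ with $\nu\geq0$, then
\[
\liminf_{R\to\infty}\sum_{j=1}^m\lambda_j(L_R)\leq m\nu.
\]
\end{lemma}

\begin{proof}
Let the components of $F$ be a basis of the span of the $\p_ju$. Put $F_R=F(R\,\cdot)$ and $G(R)=\E[F_RF_R^T]$. The matrix $G(R)$ is positive definite. Gaussian integration by parts and \eqref{Eqn_Prod} give
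\[
R\,G'(R)=\E\big[x\cdot\nabla(F_RF_R^T)\big]=2\,\E\big[(\nabla F_R)(\nabla F_R)^T\big].
\]
Thus $\frac12\operatorname{tr}(G^{-1}RG')$ is the total energy of an orthonormal basis of an $m$-dimensional subspace of $H(L_R)$. Hence
\[
\frac{\ud\log\det G}{\ud\log R}\geq2\sum_{j=1}^m\lambda_j(L_R).
\]
On the other hand, $\det G(R)=O(R^{2m\nu})$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{Thm_Main}]
Let $u$ have rank $m\geq1$, and let $\mu\leq d\leq2$ be as in Proposition \ref{Prop_Blow}. If $\mu=1$, then Lemma \ref{Lemma_Det} applies with $\nu=0$. Every bundle, trivial or not, has $\lambda_j\geq1$ for $j>N_0$. So $m\leq N_0$. From now on assume $\mu>1$.

By Lemma \ref{Lemma_Cont}, the function $R\mapsto\lambda_1(L_R)$ is continuous. Its limit points as $R\to\infty$ are the first eigenvalues of the bundles of the blow-downs, and they form a connected set. By Proposition \ref{Prop_Gap}, such an eigenvalue is at least $\delta$ if the bundle is nontrivial, and it is $0$ if the bundle is trivial. So the bundles of the blow-downs are either all trivial or all nontrivial.

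If they are all trivial, every blow-down is a harmonic polynomial of degree $\mu\in(1,2]$, up to sign. Then $\mu=d=2$, and we are in the second alternative of (2).

If they are all nontrivial, Proposition \ref{Prop_Gap} and Lemmas \ref{Lemma_Cont} and \ref{Lemma_Det} give
\[
(m-N_1)(1+\delta)\leq\liminf_{R\to\infty}\sum_{j=1}^m\lambda_j(L_R)\leq m(\mu-1)\leq m.
\]
Hence $m\leq N_1(1+\delta)/\delta$. We take $N$ to be the larger of this number and $N_0$.
\end{proof}

\section{Relation to the ellipsoidal examples}\label{S_6}

Let $n\geq3$, and let $f_{\boldsymbol h}$ be the function constructed in \cite{Yan25}. It branches along the ellipsoid
\[
E_{\boldsymbol h}:\quad\sum_{i=1}^{n-1}\frac{x_i^2}{h_i^2}=1,\qquad x_n=0,
\]
and it is asymptotic to a harmonic quadric. It shows that both thresholds in our results are sharp.

\begin{prop}
The condition $d<2$ in Theorem \ref{Thm_Main}(1) cannot be replaced by $d\leq2$, even for branched functions. The interval $[0,1]$ in Theorem \ref{Thm_Spec} cannot be replaced by $[0,1+\eta]$ for any $\eta>0$.
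\end{prop}

\begin{proof}
The branching set of $f_{\boldsymbol h}$ is compact and non-empty, so it is not invariant under any nonzero translation. Hence $f_{\boldsymbol h}$ has rank $n$. This proves the first assertion.

The bundle $L_R$ of $f_{\boldsymbol h}$ is nontrivial, but it is trivial outside a ball of radius $O(1/R)$. A point has zero capacity, so affine functions cut off near the origin are test sections which give $\limsup_{R\to\infty}\lambda_{n+1}(L_R)\leq1$. Since $n$ is arbitrary, the second assertion follows.
\end{proof}

The form $\ud f_{\boldsymbol h}$ is a limit of Lawlor's necks \cite{Yan25}, which exist on the boundary of the angle criterion \cite{Law89}. For the linear map asymptotic to $\ud f_{\boldsymbol h}$, this means that the largest singular value equals the sum of the others. This explains why such necks do not obstruct Lemma \ref{Lemma_Absorb}. There the components of $F$ are orthonormal, so the approximating linear map has many singular values close to $1$ and none larger. It is far from Lawlor's borderline case.

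Finally, we record lower bounds for the constants. On $\CC^2$, the real and imaginary parts of $\sqrt{z_1z_2}$ and $\sqrt{z_1\overline{z_2}}$ are four independent harmonic sections of degree one of the same nontrivial bundle. So $N_0\geq4$ in Theorem \ref{Thm_Spec}.

The tetrahedral function of Taubes and Wu \cite{TW20} has rank $3$. Its absolute value on $S^2$ is the first Dirichlet eigenfunction on each face of the regular tetrahedral partition. A face strictly contains a cap of radius $\arccos(1/\sqrt3)$, whose first eigenvalue is $6$, so the degree of this function is less than $2$. Hence $N\geq3$ in Theorems \ref{Thm_Main} and \ref{Thm_Cone}. We do not know whether Theorem \ref{Thm_Cone} holds with $N=3$.

\end{document}
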